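\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{asst}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\cu}[1]{\mathcal{#1}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\di{\mathrm d}
\def\1{{\mathsf 1}}
\def\bk{\mathbf k}
\def\dd{\mathsf d}
\def\Re{\operatorname{Re}}
\def\diam{\operatorname{diam}}

\title[Interacting particles in a fluctuating periodic potential]{Diffusion of interacting quantum particles in a fluctuating periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study interacting fermions or hard-core bosons on $\Z^d$ in a spatially periodic potential driven by one finite Markov chain, common to the whole lattice. Under an explicit non-degeneracy condition, we prove that a local disturbance of the infinite temperature state spreads according to a single heat equation. This holds in every dimension, at every density, and for all non-zero strengths of the interaction and of the drive. The diffusion matrix is positive definite and is given by the Green--Kubo formula. The limit holds in probability, without averaging over the drive. An example is the XXZ chain in a periodic field switched by a single telegraph signal.
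\end{abstract}
\maketitle

\section{Introduction}

A local excess of particles in a hot, interacting quantum gas is expected to spread diffusively, unless localization or an additional conservation law prevents it. One way to approach such questions is to let the potential fluctuate randomly in time. For a single particle this approach is well developed. Diffusion in a white noise potential goes back to Ovchinnikov and Erikhman \cite{OE}. Markov potentials were studied by Pillet \cite{Pillet} and Tcheremchantsev \cite{Tch}, and Kang and Schenker \cite{KS} proved a central limit theorem for them. Static backgrounds were added in \cite{Sch,STZ}.

Much less is known for interacting particles. There are bounds on diffusion constants, from below \cite{Prosen,Doyon,AD} and from above \cite{HH}, but these do not yield a heat equation. Spin chains with independent dephasing noise at each site have been studied numerically \cite{Zn}, in the limit of strong noise \cite{BBJ}, and by exact methods when the Hamiltonian is quadratic \cite{EP}. In circuits of independent random gates the mean density obeys a discrete heat equation \cite{KVH,RPK}. These noisy models supply fresh randomness at every point of space, so that local decoherence is built in. Exactly solvable models aside, we know of no derivation of the heat equation for an interacting quantum lattice gas that dispenses with such local sources of noise, or with heat baths in their place.

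In this paper the only source of randomness is one signal, shared by the entire infinite system. The Hamiltonian at time $t$ is $H_{\omega(t)}$, with
\begin{equation}\label{eq:H}
H_\omega=\sum_{\{x,y\}:\,|x-y|=1}(a_x^*a_y+a_y^*a_x)+\sum_{\{x,y\}}W(x-y)n_xn_y+\sum_xv_x(\omega)n_x ,
\end{equation}
where
\begin{enumerate}
\item $a_x$ annihilates a fermion or a hard-core boson at $x\in\Z^d$, and $n_x=a_x^*a_x$,
\item $W$ is a fixed pair interaction,
\item $\omega(t)$ is a Markov chain on a finite set, and
\item $v_x(\omega)$ is periodic in $x$ under translations in $N\Z^d$.
\end{enumerate}
(Section \ref{sec:main} has the precise assumptions.) For each path of the chain the evolution is unitary and commutes with the translations in $N\Z^d$.

We start the gas in the infinite temperature state of density $\rho$, modified in a bounded region, and write $\rho+m_t(x)$ for the quantum expectation of $n_x$ at time $t$. Suppose, for example, that we condition an orbital $\psi_0$ to be occupied. For free fermions one finds $m_t(x)=(1-\rho)|\psi_t(x)|^2$, where $\psi_t$ solves the one-particle Schr\"odinger equation. This is the problem of Hamza, Kang and Schenker \cite{HKS}. They showed that the mean of $|\psi_t|^2$ converges to a \emph{superposition} of diffusions, one for each value of the conserved quasi-momentum.

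Our main result is that an interaction of any strength replaces this superposition by a \emph{single} diffusion:
\begin{equation}\label{eq:intro}
\lim_{\tau\to\infty}\sum_{x}\e^{\im\bk\cdot x/\sqrt\tau}\,m_{\tau t}(x)=\overline m\,\e^{-t\,\bk\cdot D\bk},\qquad \overline m=\sum_xm_0(x).
\end{equation}
The matrix $D=D(\rho)$ is positive definite and does not depend on the initial disturbance. The left hand side is not averaged over the chain; it converges in mean square. In position space, \eqref{eq:intro} says that for each Schwartz function $\phi$,
\[
\sum_x\phi(x/\sqrt\tau)\,m_{\tau t}(x)\longrightarrow\int_{\R^d}\phi(x)u_t(x)\,\di x
\]
in probability, where $\partial_tu=\nabla\cdot D\nabla u$ and $u_0=\overline m\,\delta$.

Here is a concrete case. Take the spin-$\frac12$ XXZ chain with any anisotropy $\Delta\neq0$, and add a longitudinal field $\pm\lambda\,(\dots,0,1,3,0,1,3,\dots)$ whose overall sign flips at the times of one Poisson process. Then \eqref{eq:intro} holds for every $\lambda\ne0$. A second case, in any dimension and with nearest neighbor interaction, is the jiggling potential $v_x(\omega)=U(x-\omega)$ of \cite{HKS}. Here $\omega(t)$ is a random walk on $\Z^d/N\Z^d$, $N\geq3$, and $U$ is a non-zero multiple of the indicator function of $N\Z^d$.

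The proof in \cite{HKS} perturbs an isolated eigenvalue of a generator. That route is closed here: products of slow density modes leave no gap, and the commutator with $H_\omega$ is unbounded. The noise, moreover, gives no direct control of any local degree of freedom. The main new step is an \emph{edge estimate} (Lemma \ref{lem:edge}). It states that an observable which is almost conserved by every $H_\omega$ is close to local equilibrium near the boundary of its support. The mechanism is that the gas acts as its own bath. The flows of the $H_\omega$ can be combined so as to couple a coherence near the boundary to many particles outside the support, and these particles dephase it. Control at the boundary suffices, because it is only there that the support can grow.

Several ingredients have familiar origins. We use Pillet's augmented space \cite{Pillet}, the martingale method of Kipnis and Varadhan \cite{KV}, and a fluctuation--dissipation relation of the kind introduced by Varadhan \cite{Var} (see also \cite{LY}). Generating missing directions by brackets is H\"ormander's idea \cite{Hor}, and we make it quantitative with product formulas of high order, as in \cite{Suz,CW}. Global control of periodic arrays appears in \cite{Lloyd}. The description of operator growth by the ends of strings is taken from work on random circuits \cite{KVH,RPK}.

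\section{Statement of the main result: A single diffusion}\label{sec:main}

\subsection{Assumptions}
The operators $a_x$ satisfy $a_x^2=0$ and $a_xa_x^*+a_x^*a_x=1$. Operators at different sites anticommute (fermions) or commute (hard-core bosons). For finite $Q\subset\Z^d$, let $\cu A_Q$ be the algebra of polynomials in $a_x,a_x^*$, $x\in Q$, that commute with $\sum_{x\in Q}n_x$. Put $\cu A=\bigcup_Q\cu A_Q$, and let $\tau_y$ be translation by $y$. A \emph{bond} is a pair of nearest neighbors, a \emph{sublattice} is a coset of $N\Z^d$, and $\Lambda=[0,N)^d\cap\Z^d$. \emph{Periodic} always refers to $N\Z^d$.

\begin{asst}
The process $\omega(t)$ is a stationary, irreducible, continuous time Markov chain on a finite set $\Omega$.
\end{asst}

We write $\mu$ for its invariant measure and $\E$ for expectation. Reversibility is not required. The fluctuations must be able to tell the bonds of a period cell apart:

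\begin{asst}\label{as:v}
The potential $v_x(\omega)\in\R$ is periodic in $x$, with $N\ge3$. If $(x,y)$ and $(x',y')$ are ordered pairs of nearest neighbors that are not translates of each other under $N\Z^d$, then $(v_x-v_y)-(v_{x'}-v_{y'})$ is not constant on $\Omega$.
\end{asst}

This holds for generic $v$ as soon as $\Omega$ has two points. Finally, the particles must interact:

\begin{asst}\label{as:W}
The function $W:\Z^d\setminus\{0\}\to\R$ is even, is not identically zero, and vanishes for $|x|_\infty\ge N/2$.
\end{asst}

\subsection{Main result}
Fix $0<\rho<1$. Let $\nu$ be the infinite temperature state of density $\rho$, whose density matrix in $Q$ is $\prod_{x\in Q}\rho^{n_x}(1-\rho)^{1-n_x}$. It is a trace on $\cu A$. Let $U_t$ be the Heisenberg evolution of the infinite system,
\[
\partial_tU_tf=U_tA_{\omega(t)}f,\qquad A_\omega=\im[H_\omega,\cdot\,],\qquad U_0=1 .
\]
The initial state is $\nu(f_0\,\cdot\,)$, where $f_0\in\cu A$, $f_0\ge0$ and $\nu(f_0)=1$. The excess density and the density correlation function are
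\[
m_t(x)=\nu(f_0\,U_tn_x)-\rho,\qquad \cu S_t(x,y)=\nu(n_x\,U_tn_y)-\rho^2 .
\]
The current through a cell in the direction $\bk\in\R^d$ is
\[
J=\im\sum_{x\in\Lambda}\sum_{l=1}^d\bk_l\,(a_x^*a_{x+e_l}-a_{x+e_l}^*a_x).
\]

\begin{thm}\label{thm:main}
Under Assumptions 1--3, the limit
\begin{equation}\label{eq:GK}
\bk\cdot D\bk=\frac1{N^d\rho(1-\rho)}\lim_{\lambda\downarrow0}\int_0^\infty\e^{-\lambda t}\sum_{y\in N\Z^d}\E\,\nu\big((\tau_yJ)(U_tJ)\big)\,\di t
\end{equation}
exists and defines a positive definite matrix $D$. For every $f_0$, $\bk$ and $T<\infty$, with $\overline m=\sum_xm_0(x)$,
\begin{equation}\label{eq:main}
\lim_{\tau\to\infty}\ \sup_{0\le t\le T}\ \E\,\Big|\sum_x\e^{\im\bk\cdot x/\sqrt\tau}\,m_{\tau t}(x)-\overline m\,\e^{-t\,\bk\cdot D\bk}\Big|^2=0 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:msd}
\lim_{t\to\infty}\frac1{tN^d}\sum_{x\in\Lambda}\sum_{y\in\Z^d}\big(\bk\cdot(y-x)\big)^2\,\E\,\cu S_t(x,y)=2\rho(1-\rho)\,\bk\cdot D\bk .
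\end{equation}
\end{thm}

\begin{rem*}
No parameter is required to be small or large: the assumptions are unchanged if $v$ and $W$ are multiplied by non-zero constants. The theorem concerns local disturbances of equilibrium. We do not derive the nonlinear equation expected for a macroscopic density profile, nor do we prove almost sure convergence in \eqref{eq:main}.
\end{rem*}

Below, $C$ and $c$ are positive constants that may depend on the model and on $\rho$.

\section{Augmented space analysis}

\subsection{Strings and local equilibrium}
Let $\cu H$ be the completion of $\{f\in\cu A:\nu(f)=0\}$ in the inner product $\ip{f,g}=\nu(f^*g)$. It has an orthogonal basis of \emph{strings}. These are the number conserving ordered products $\prod_{x\in S}q_x$, where the \emph{support} $S$ is finite and non-empty and $q_x\in\{n_x-\rho,\,a_x,\,a_x^*\}$. A finite combination of strings is called \emph{local}. Functions of $S$ are regarded as diagonal operators on $\cu H$. Let $O_x$ be the projection onto the strings that are \emph{off-diagonal} at $x$, meaning $q_x\in\{a_x,a_x^*\}$.

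Let $E_Q$ be the orthogonal projection onto the elements that commute with $\cu A_Q$. It discards the strings that are off-diagonal somewhere in $Q$, and averages the others over the permutations of $Q$. In particular, it fixes the strings with $S\cap Q=\emptyset$. For a bond $b$ put $\nabla_b=1-E_b$. Then $O_x\le\nabla_b$ for $x\in b$, and exchanging the two sites of $b$ moves a vector $u$ by at most $2\norm{\nabla_bu}$. Every permutation of a cube $Q=Q(x,\ell)=x+[-\ell,\ell]^d$, $\ell\geq1$, is a product of at most $|Q|^2$ such exchanges. Hence
\begin{equation}\label{eq:poinc}
\norm{(1-E_Q)u}^2\le C|Q|^4\sum_{b\subset Q}\norm{\nabla_bu}^2 .
\end{equation}

An \emph{interaction} of range $\ell$ and strength $s$ is a formal sum $X=\sum_yX_y$ of self-adjoint $X_y\in\cu A_{Q(y,\ell)}$ with operator norms at most $s$. We write $A_X=\im[X,\cdot\,]$. Each $A_{X_y}$ is bounded and skew-adjoint on $\cu H$, and vanishes when multiplied on either side by $E_{Q(y,\ell)}$.

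We use two standard facts (see \cite[\S6.2]{BR}, \cite{LR}, and \cite{NSY} for fermions). First, an $n$-fold commutator of a local element with interactions of bounded range and strength has operator norm $O(C^nn!)$ and is supported within distance $Cn$. Second, time dependent interactions with exponential decay generate automorphisms that are limits of their finite volume versions and obey Lieb--Robinson bounds. These automorphisms preserve $\nu$, so they are unitary on $\cu H$.

\subsection{The generator at fixed quasi-momentum}
For $k\in\R^d$ let $\cu H_k$ be the Hilbert space obtained from the local elements and the semi-definite form
\[
\ip{f,g}_k=\sum_{y\in N\Z^d}\e^{\im k\cdot y}\ip{f,\tau_yg} .
\]
Thus $f$ stands for the formal sum $\sum_y\e^{\im k\cdot y}\tau_yf$, and $\ip{f,f}_k$ is the squared norm of this sum per cell. One string from each translation class gives an orthogonal basis of $\cu H_k$. A periodic operator with finitely many entries in each row and column acts on the local elements of $\cu H_k$, and also on formal series of strings. \emph{Homogeneous inequalities between quadratic forms of such operators pass from $\cu H$ to $\cu H_k$}: apply them to partial sums over a large box and divide by its volume.

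By the two facts above, local elements are analytic vectors for $A_\omega$ in $\cu H_k$, and hence form a core. Also $U_t$ is unitary on $\cu H_k$, and for local $f,g$ the series for $\ip{f,U_tg}_k$ converges exponentially fast. With $z_k=\sum_{x\in\Lambda}\e^{\im k\cdot x}(n_x-\rho)$ we have
\begin{equation}\label{eq:FT}
\sum_x\e^{\im k\cdot x}m_t(x)=\ip{f_0-1,U_tz_k}_k .
\end{equation}
Conservation of particle number reads $A_\omega z_0=0$ in $\cu H_0$.

The augmented space is $\cu K_k=L^2(\Omega,\mu;\cu H_k)$, with $\cu H_k$ embedded as the constant functions. Let $P_0$ be the average over $\omega$, let $P_0^\perp=1-P_0$, and let $-B$ be the generator of the chain. Define
\[
L=B-A,\qquad (AF)(\omega)=A_\omega F(\omega).
\]
Since the chain is finite and irreducible, $B=BP_0^\perp$ is bounded and
\begin{equation}\label{eq:gap}
\Re\ip{F,LF}=\Re\ip{F,BF}\ge c\norm{P_0^\perp F}^2 .
\end{equation}
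For $F$ in the domain of $L$, Dynkin's formula gives
\begin{equation}\label{eq:dynkin}
U_tF(\omega(t))=F(\omega(0))-\int_0^tU_s(LF)(\omega(s))\,\di s+\cu M_t .
\end{equation}
The martingale $\cu M_t$ is the compensated sum of the jumps $U_s\big(F(\omega(s))-F(\omega(s-))\big)$, and $\E\norm{\cu M_t}^2=2t\Re\ip{F,BF}$. Taking expectations gives Pillet's formula $\E_\omega U_tF(\omega(t))=(\e^{-tL}F)(\omega)$.

\section{The edge estimate}\label{sec:edge}

In this section we work in $\cu H$ and fix a direction $e\in\{\pm e_1,\dots,\pm e_d\}$. The following weights single out the sites of $S$ that lie farthest in that direction:
\[
w_x(S)=\Phi_x(S)^{-p},\qquad\Phi_x(S)=\sum_{y\in S}\varphi\big(e\cdot(y-x)\big),
\]
where
\[
\begin{cases}
\varphi(s)=(1+\max(-s,0))^{-2},\quad p=7,&\text{if }d=1,\\
\varphi(s)=\e^{\beta s},\quad p=1,&\text{if }d\ge2 .
\end{cases}
\]
The small number $\beta>0$ is fixed in the proof. If $d=1$ and $x$ is the $i$th site of $S$ counted from the end, then $i\le\Phi_x\le i+1$. In all dimensions, therefore,
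\begin{equation}\label{eq:sumw}
\sum_{x\in S}w_x(S)\le C .
\end{equation}
For $b=\{x,x+e_l\}$ put $w_b=w_x$, and define
\[
\norm u_e^2=\sum_b\norm{w_b^{1/2}\nabla_bu}^2,\qquad \dd(u)=\max_{\omega}\sup_{|t|\le1}\norm{\e^{tA_\omega}u-u}.
\]

\begin{lem}[Edge estimate]\label{lem:edge}
If $\beta$ is small enough, then $\norm u_e\le C\,\dd(u)$ for all $u\in\cu H$. The same holds for $u\in\cu H\otimes\C^j$ if $A_\omega$ is replaced by $A_\omega-\mathsf a_\omega$, for any skew-Hermitian $j\times j$ matrices $\mathsf a_\omega$.
\end{lem}

The proof occupies the rest of the section. We write $\Theta_\ell$ for any quantity of the form $C\ell^C$ if $d=1$, or $C\ell^C\e^{C_0\beta\ell}$ if $d\ge2$, where \emph{$C_0$ does not depend on $\beta$}. Thus $\varphi(s')\le\Theta_\ell\varphi(s)$ whenever $|s-s'|\le\ell$.

\subsection{Properties of the weights}
An operator \emph{moves supports by at most $\ell$} if it connects two strings only when each support lies within distance $\ell$ of the other. It \emph{acts inside $Q$} if it commutes with all functions of $S\setminus Q$ and with $[f,\cdot\,]$ for all $f\in\cu A$ supported outside $Q$. A \emph{test operator of range $\ell$} is a sum
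\[
M=\sum_xK_xw_xK_x,
\]
where $K_x$ is an orthogonal projection that acts inside $Q(x,\ell)$ and satisfies $K_xE_{Q(x,\ell)}=0$. The form $\norm\cdot_e^2$ is given by a sum of $d$ test operators of range $1$.

\begin{lem}\label{lem:weights}
Let $\ell\geq1$.
\begin{enumerate}
\item If a random operator $K$ moves supports by at most $\ell$, and $\E\norm{Kv}^2\le a\norm v^2$ for all $v$, then $\E\norm{w_x^{1/2}Kv}^2\le a\,\Theta_\ell\norm{w_x^{1/2}v}^2$.
\item If $M$ is a test operator of range $\ell$, then $\norm{M^{1/2}u}\le\Theta_\ell\norm u_e$. Also $\norm u_e\le C\norm u$.
\item If in addition $X$ is an interaction of range $\ell$ and strength $1$ with finitely many terms, then $|\ip{u,[A_X,M]u}|\le\Theta_\ell\norm u_e^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $K$ changes $w_x$ by at most a factor $\Theta=\Theta_\ell\geq2$. Split $v=\sum_iv_i$ according to the shells $\Theta^i\le w_x<\Theta^{i+1}$. Each $Kv_i$ lives on three adjacent shells, so $\norm{w_x^{1/2}Kv}^2\le3\sum_i\Theta^{i+2}\norm{Kv_i}^2$. Now take expectations.

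(2) For $Q=Q(y,\ell)$ and a function $h$ of $S$, put $h^Q(S)=h((S\setminus Q)\cup\{y\})$. Then $h^Q$ commutes with every operator that acts inside $Q$. On strings that meet $Q$, the ratio of $w_x$ to $w_x^Q$ lies between $\Theta_\ell^{-1}$ and $\Theta_\ell$. Suppose that $K$ acts inside $Q=Q(x,\ell)$ and $KE_Q=E_QK=0$. Replacing $w_x$ by $w_x^Q$ and using \eqref{eq:poinc}, we get
\begin{equation}\label{eq:K}
\norm{w_x^{1/2}Ku}^2\le\Theta_\ell\norm K^2\sum_{b\subset Q}\norm{w_b^{1/2}\nabla_bu}^2 .
\end{equation}
Summing over $x$ gives the first claim. The second follows from \eqref{eq:sumw} and part (1), with $K=\nabla_b$ and $v=\1_{S\cap b\ne\emptyset}\,u$.

(3) Fix $x$. For $Q=Q(y,\ell)$ let
\[
h_y=\1_{S\cap Q\neq\emptyset}\;w_x^Q\,\varphi(e\cdot(y-x))/\Phi_x^Q .
\]
On strings that meet $Q$ we have $|w_x-w_x^Q|\le\Theta_\ell h_y$, and $\sum_yh_y\le\Theta_\ell w_x$. The operator $A_{X_y}$ lives on these strings and commutes with $w_x^Q$ and $h_y$. Therefore
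\[
|\ip{v,[A_X,w_x]v}|\le\sum_y|\ip{v,[A_{X_y},w_x-w_x^{Q(y,\ell)}]v}|\le\Theta_\ell\ip{v,w_xv}.
\]
Use this with $v=K_xu$ for the middle term in
\[
[A_X,K_xw_xK_x]=[A_X,K_x]w_xK_x+K_x[A_X,w_x]K_x+K_xw_x[A_X,K_x].
\]
The operator $[A_X,K_x]$ has norm at most $C\ell^d$, and \eqref{eq:K} applies to it on $Q(x,3\ell)$. The claim follows by the Cauchy--Schwarz inequality and a sum over $x$.
\end{proof}

\subsection{Circuits generated by the drive}
For a class $\kappa$ of bonds modulo $N\Z^d$, let $X_\kappa=\sum_{\{x,y\}\in\kappa}(a_x^*a_y+a_y^*a_x)$. The bonds in a class are disjoint. Let $\cu W$ be the pair interaction in \eqref{eq:H}.

\begin{lem}\label{lem:lie}
The real Lie algebra generated by the derivations $A_\omega$ contains every $A_{X_\kappa}$ and $A_{\cu W}$.
\end{lem}

\begin{proof}
The differences $H_\omega-H_{\omega'}$ are periodic potentials. By Assumption \ref{as:v}, their span contains a potential $V=\sum V_xn_x$ for which the numbers $(V_x-V_y)^2$ are non-zero and distinct for distinct classes of bonds. Now $A_V^2$ multiplies $X_\kappa$ by $-(V_x-V_y)^2$ and annihilates functions of the occupation numbers. So a polynomial in $A_V$ extracts $X_\kappa$ from $H_\omega$. Next, $[X_\kappa,[V,X_\kappa]]$ is a non-zero multiple of $\sum_{\{x,y\}\in\kappa}(n_x-n_y)$. These sums span the periodic potentials modulo the total particle number, which acts trivially on $\cu A$. Subtracting hopping and potential from $H_\omega$ leaves $\cu W$.
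\end{proof}

A \emph{gate} is an operator $\e^{tA_X}$ with $0\le t\le1$ and $X=\pm X_\kappa$ or $\pm\cu W$. A \emph{circuit of depth $\ell$} is a product of $\ell$ gates. Each such $X$ is a sum of commuting terms, so a circuit of depth $\ell$ moves supports by at most $C\ell$.

A circuit can only be approximated by the flows $\e^{tA_\omega}$, and the error is not small on long strings. Thus $\dd(u)$ gives no obvious bound on $\norm{gu-u}$ for a circuit $g$. The error is small, however, when seen from the edge.

\begin{lem}\label{lem:transfer}
Let $\beta$ be small and $\eta>0$. For every circuit $g$ of depth $\ell$, test operator $M$ of range $\ell$, and $0<\epsilon<1$,
\[
\big|\,\norm{M^{1/2}gu}-\norm{M^{1/2}u}\,\big|\le\epsilon\norm u_e+C_\eta\,\ell\,(\Theta_\ell/\epsilon)^\eta\,(\norm M^{1/2}+\epsilon)\,\dd(u),
\]
where $\Theta_\ell$ does not depend on $\eta$. This holds in both settings of Lemma \ref{lem:edge}.
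\end{lem}

\begin{proof}
Let $X$ generate a gate. By Lemma \ref{lem:lie}, $A_X$ is a Lie polynomial in the $A_\omega$ of degree at most $q$, with one $q$ for all gates. Fix an integer $K>q$. Treat the $A_\omega$ for a moment as free symbols, and consider the Lie algebra generated by the elements $t^jA_\omega$, $j\ge1$, modulo $t^K$. It is finite dimensional and nilpotent, and it contains $t^qA_X$. A connected Lie group is generated by the one-parameter subgroups of any generating set of its Lie algebra. Hence there is a finite product
\[
\tilde s(t)=\prod_i\exp(c_it^{j_i}A_{\omega_i})
\]
that agrees with $s(t)=\exp(t^qA_X)$ modulo $t^K$, as a formal series.

Return to the actual derivations, and put $\psi(t)=\tilde s(t)s(t)^{-1}$. Then $\psi'(t)=A_{Y(t)}\psi(t)$, where expansion in nested commutators gives $Y(t)=\sum_nt^nY_n$ for small $t$. The interaction $Y_n$ has range $C(n+1)$, with $C$ independent of $K$, and strength $C_K^{n+1}$. By the formal identity $A_{Y_n}=0$ for $n<K-1$, so we drop those terms.

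Split each gate of $g$ into $P$ equal steps. Then $g=s_1\cdots s_{\ell P}$, where each $s_i$ is of the form $s(t)$ with $t\le P^{-1/q}$. Put $\tilde g=\tilde s_1\cdots\tilde s_{\ell P}$ and $g_i=s_1\cdots s_{i-1}$. Then
\[
\tilde g=(g_1\psi_1g_1^{-1})\cdots(g_{\ell P}\psi_{\ell P}g_{\ell P}^{-1})\,g .
\]
Each $g_i$ is a circuit of depth at most $\ell$. So a path $v(\sigma)$ leads from $\tilde gu$ to $gu$ under a time dependent interaction $\sum_{n\ge K-1}Y_n(\sigma)$, where $Y_n(\sigma)$ has range $C(\ell+n)$ and its strength has time integral at most $\ell P(C_KP^{-1/q})^{n+1}$. Given $0<\epsilon'<1$, these integrals are at most $\ell\epsilon'\e^{-n}$ for a choice of $P\le C_K'(\epsilon')^{-q/(K-q)}$.

For small $\beta$ we have $\sum_n\e^{-n}\Theta_{C(\ell+n)}\le\Theta_\ell$. By Lemma \ref{lem:weights}(3), the derivatives of $\norm{v(\sigma)}_e^2$ and of $\norm{M^{1/2}v(\sigma)}^2$ are then bounded by $a(\sigma)\norm{v(\sigma)}_e^2$, with $\int a\le\epsilon'\Theta_\ell$. Choose $\epsilon'=\epsilon^2/(3\Theta_\ell)$. Gronwall's inequality gives
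\[
\big|\,\norm{M^{1/2}gu}^2-\norm{M^{1/2}\tilde gu}^2\,\big|\le\epsilon^2\norm{\tilde gu}_e^2 .
\]
(Apply the argument to the finite volume evolutions and pass to the limit, using that the forms are bounded.)

Finally, $\norm{\tilde gu-u}\le C_K\ell P\,\dd(u)$ and $\norm{\tilde gu}_e\le\norm u_e+C\norm{\tilde gu-u}$. The claim follows on taking $K$ so large that $2q/(K-q)\le\eta$. In the vector valued setting, the bound on $\norm{\tilde gu-u}$ holds after multiplying $\tilde g$ by a unitary matrix on $\C^j$, which affects none of the forms.
\end{proof}

The next lemma expresses the dephasing of a coherence by the particles outside the support.

\begin{lem}\label{lem:dephase}
For every sublattice $\alpha$ and $\ell\ge2$ there is a random circuit $g$ of depth at most $C\ell$, commuting with all $O_x$, with the following property. If $x\in\alpha$ and $I$ consists of $m$ consecutive sites among $x+e,\dots,x+\ell e$, then
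\[
\E\norm{\1_{S\cap I=\emptyset}\,O_x\,g\,v}^2\le C\e^{-cm}\norm v^2,\qquad v\in\cu H .
\]
\end{lem}

\begin{proof}
The circuit $\exp(\frac\pi2A_{X_\kappa})$ exchanges $n_x$ and $n_y$ for each bond $\{x,y\}\in\kappa$. The group generated by these exchanges contains all permutations of $\Lambda$, repeated periodically. Composing a suitable one with an exchange across a face of the cell shifts one sublattice by $Ne_l$ and another by $-Ne_l$. So the group contains all shifts of the sublattices by vectors in $N\Z^d$ with sum zero.

Put $N'=N^{d+1}$ and $G_i=\sum_{y\in\alpha}n_yn_{y+(1+iN')e}$. By Assumption \ref{as:W}, some two distinct sublattices are coupled in $\cu W$, and they are coupled at exactly one displacement. There are at least three sublattices. Hence an element of the group transforms $\cu W$ into an interaction $\cu W'$ in which the coupling of $\alpha$ to $\alpha+e$ is a non-zero multiple of $G_0$. The group also contains shifts $\mathsf t$ and $\mathsf t'$ that move $\alpha+e$, respectively $\alpha$, by $N'e$ relative to all other sublattices. Then $(\mathsf t-1)(\mathsf t'-1)\cu W'$ is a non-zero multiple of $2G_0-G_1-G_{-1}$, and $\mathsf tG_i=G_{i+1}$.

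Let $\theta_2,\dots,\theta_\ell$ be independent and uniform in $[0,2\pi]$, and put $\theta_i=0$ for other $i$. Let $g=\e^{A_G}$, where
\[
G=\sum_i\theta_i(2G_i-G_{i+1}-G_{i-1})=\sum_{i\ge1}(2\theta_i-\theta_{i-1}-\theta_{i+1})G_i .
\]
All terms commute. The $i$th factor of $g$ is a circuit of bounded depth conjugated by $\mathsf t^i$. The powers of $\mathsf t$ telescope, so $g$ has depth at most $C\ell$.

Fix the off-diagonal factors of a string. Record them by $\varsigma(y)=1$ if $q_y=a_y^*$, $\varsigma(y)=-1$ if $q_y=a_y$, and $\varsigma(y)=0$ otherwise. The strings with a given $\varsigma\neq0$ span a copy of the $L^2$ space of the independent Bernoulli variables $n_y$ with $\varsigma(y)=0$. On this space $g$ is a constant phase times multiplication by $\prod_y\e^{\im\gamma_yn_y}$, where
\[
\gamma_y=\sum_{i\ge1}(2\theta_i-\theta_{i-1}-\theta_{i+1})\,\varsigma\big(y-(1+iN')e\big)\qquad\text{for }y\in\alpha+e .
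\]

We may assume that $\varsigma(x)\ne0$ and $\varsigma=0$ on $I$. Let $x'$ be the last of the sites $x,\,x+N'e,\,x+2N'e,\dots$ that precedes $I$ and has $\varsigma(x')\ne0$. At least $m/N'-4$ of the sites $y_i=x'+(1+iN')e$ with $3\le i\le\ell$ lie in $I$. For these, by the choice of $x'$,
\[
\gamma_{y_i}=-\varsigma(x')\,\theta_{i-1}+(\text{a function of }\theta_i,\theta_{i+1},\dots).
\]
So these $\gamma_{y_i}$ are independent and uniform modulo $2\pi$.

The projection $\1_{S\cap I=\emptyset}$ is dominated by the projection $\Pi$ onto the functions that do not depend on these $n_{y_i}$. In one Bernoulli variable, conjugating the projection onto constants by $\e^{\im\gamma n}$ and averaging over $\gamma$ gives the diagonal matrix with entries $1-\rho$ and $\rho$. Thus $\norm{\E\,g^{-1}\Pi g}\le\max(\rho,1-\rho)^{m/N'-4}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:edge}}
We first reduce to the test operator $M=\sum_xw_xO_x$. For $b=\{x,y\}\in\kappa$ we have
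\[
\nabla_b=O_x+(1-O_x)O_y+\Pi_b,
\]
where $\Pi_b$ projects onto the vectors whose factor on $b$ is $n_x-n_y$. The gate $s_\kappa=\exp(\frac\pi4A_{X_\kappa})$ turns this factor into an off-diagonal one, so $\Pi_b=\Pi_bs_\kappa^{-1}O_xs_\kappa$. By Lemma \ref{lem:weights}(1),
\[
\norm u_e\le C\norm{M^{1/2}u}+C\sum_\kappa\norm{M^{1/2}s_\kappa u}.
\]
Lemma \ref{lem:transfer}, with a small fixed $\epsilon$, now gives
\begin{equation}\label{eq:reduce}
\norm u_e^2\le C_1\norm{M^{1/2}u}^2+C\,\dd(u)^2 .
\end{equation}

Put $\ell_m=m^2$ and $\epsilon_m=m^{-3}$ if $d=1$. Put $\ell_m=2m$ and $\epsilon_m=\e^{-\beta m/2}$ if $d\ge2$. Call $x$ \emph{$m$-exposed} if $S$ misses $m$ consecutive sites among $x+e,\dots,x+\ell_me$. Every site is $m$-exposed for large $m$. Given $m_0\ge2$, let $m(x,S)$ be the least such $m\ge m_0$. Then
\[
M=\sum_\alpha\sum_{m\ge m_0}M_{m,\alpha},\qquad M_{m,\alpha}=\sum_{x\in\alpha}w_x\,\1_{m(x,S)=m}\,O_x ,
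\]
and $M_{m,\alpha}$ is a test operator of range $\ell_m$. We claim that
\begin{equation}\label{eq:rare}
\norm{M_{m,\alpha}}\le C\epsilon_m^2\qquad\text{for }m>m_0 .
\end{equation}
Indeed, only sites $x\in S$ that are not $(m-1)$-exposed contribute. If $d=1$, such a site has at least $m-1$ sites of $S$ beyond it, and the total weight is at most $\sum_{i\ge m}i^{-7}$. If $d\ge2$, then $x+se\in S$ for some $s\ge m$, and $w_x=\e^{-\beta s}w_{x+se}$. The total weight is then at most $\sum_{s\ge m}\e^{-\beta s}$.

Let $g$ be the random circuit of Lemma \ref{lem:dephase} for $\alpha$ and $\ell_m$. Apply Lemma \ref{lem:weights}(1) with $v=O_xu$, and sum over $x$ and over the at most $\ell_m$ choices of $I$. This gives
\[
\E\norm{M_{m,\alpha}^{1/2}\,gu}^2\le\Theta_{\ell_m}\e^{-cm}\norm u_e^2 ,
\]
with $c$ independent of $\beta$. By Lemma \ref{lem:transfer} with $\epsilon=\epsilon_m$,
\begin{multline*}
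\norm{M_{m,\alpha}^{1/2}u}^2\le3\big(\Theta_{\ell_m}\e^{-cm}+\epsilon_m^2\big)\norm u_e^2\\
+C_\eta\,\ell_m^2\,(\Theta_{\ell_m}/\epsilon_m)^{2\eta}\big(\norm{M_{m,\alpha}}+\epsilon_m^2\big)\,\dd(u)^2 .
\end{multline*}
Fix $\beta$ so small that the first coefficient is summable in $m$. Then fix $\eta$ so small that the second is summable, which is possible by \eqref{eq:rare}. Finally, fix $m_0$ so large that the first coefficients sum, over $\alpha$ and $m\ge m_0$, to less than $1/(2C_1)$. Substitution in \eqref{eq:reduce} completes the proof. \qed

\section{Analysis of $L$ near $k=0$ and the proof of Theorem \ref{thm:main}}

From now on $\beta$ is fixed. Let $\overline w_x$ be the sum of the weights $w_x$ over the $2d$ directions, and define $\overline w_b$ likewise. We measure the size of a string by
\[
r(S)=1+\diam S\quad(d=1),\qquad r(S)=1+\sum_e\log\sum_{y\in S}\e^{\beta e\cdot y}\quad(d\ge2).
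\]
This function is translation invariant and comparable to $1+\diam S$. It can change only at the edge: for a cube $Q=Q(y,\ell)$ of fixed size, on strings that meet $Q$,
\begin{equation}\label{eq:r}
|r-r^Q|\le C\,\overline w_y^Q\le C .
\end{equation}
For a function $h\ge0$ of $S$, define on $\cu H_k$ and $\cu K_k$
\[
\cu E(F;h)=\Big\langle F,\sum_b\nabla_b\,\overline w_bh\,\nabla_bF\Big\rangle,\qquad \norm F_+^2=\cu E(F;1)+\norm{P_0^\perp F}^2 .
\]
Note that $\norm F_+\le C\norm F$ and $\norm{z_k}_+\le C|k|$. Since $J$ consists of off-diagonal strings on bonds, also $|\ip{F,J}|\le C|\bk|\norm F_+$.

\subsection{Consequences of the edge estimate}

\begin{lem}\label{lem:coercive}
Uniformly in $k$, for $F$ in the domain of $L$,
\begin{equation}\label{eq:coercive}
\norm F_+\le C\big(\norm{P_0^\perp F}+\norm{LF}\big).
\end{equation}
If $\xi\in\cu K_k$ satisfies $|\ip{F,\xi}|\le\delta\norm F_+$ for all $F$, and $0<\lambda\le1$, then $u=(\lambda+L)^{-1}\xi$ obeys
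\begin{equation}\label{eq:resolvent}
\lambda\norm u^2+\norm u_+^2\le C\delta^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:KV}
\E\,\Big\Vert\int_0^tU_s\xi(\omega(s))\,\di s\Big\Vert^2\le C\delta^2(1+t).
\end{equation}
\end{lem}

\begin{proof}
For local $F:\Omega\to\cu H$ we have
\[
\dd(P_0F)\le\max_\omega\big(2\norm{F(\omega)-P_0F}+\norm{A_\omega F(\omega)}\big).
\]
Lemma \ref{lem:edge} therefore gives
\begin{equation}\label{eq:coerciveA}
\norm F_+\le C\big(\norm{P_0^\perp F}+\norm{AF}\big).
\end{equation}
This passes to $\cu K_k$, and then from the core to the domain. Since $AF=BP_0^\perp F-LF$, we obtain \eqref{eq:coercive}.

By \eqref{eq:gap}, $\lambda\norm u^2+c\norm{P_0^\perp u}^2\le\delta\norm u_+$. Also $\norm{Lu}\le\lambda\norm u+\norm\xi$ and $\norm\xi\le C\delta$. So \eqref{eq:coercive} gives $\norm u_+^2\le C\delta\norm u_++C\delta^2$, and \eqref{eq:resolvent} follows. For \eqref{eq:KV}, write $\xi=\lambda u+Lu$ with $\lambda=1/(1+t)$ and apply \eqref{eq:dynkin} to $u$.
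\end{proof}

The next lemma says that particle number is the only conserved quantity. It fails for free fermions.

\begin{lem}\label{lem:ergodic}
In $\cu K_0$, the vectors $Lh$ with $h$ local are dense in $z_0^\perp$. If $V$ is local and orthogonal to $z_0$ in $\cu H_0$, then for each $T$,
\begin{equation}\label{eq:mixing}
\lim_{k\to0}\ \sup_{\phi\in\cu H_k,\ \norm\phi\le1}\ |k|^2\int_0^{T/|k|^2}\E\,|\ip{\phi,U_sV}_k|^2\,\di s=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $u=(u_1,\dots,u_j)$ be an orthonormal basis of a finite dimensional subspace of $\cu H_0$ that is invariant under all $\e^{tA_\omega}$. Then $A_\omega u=\mathsf a_\omega u$ with skew-Hermitian matrices $\mathsf a_\omega$. The vector valued form of \eqref{eq:coerciveA}, which has the same proof, gives $\cu E(u;1)=0$. So each $u_i$ is a combination of the formal series
\[
Z_n=\sum_{|S|=n}\ \prod_{x\in S}(n_x-\rho),
\]
summed over translation classes. Only $Z_1=z_0$ has finite norm. Thus $z_0^\perp$ has no non-zero invariant subspace of finite dimension.

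If $L^*F=0$ in $\cu K_0$, then $P_0^\perp F=0$ as in \eqref{eq:gap}, so $A_\omega F=0$ for all $\omega$ and $F\in\C z_0$. This proves the first claim.

For the second, let $\Gamma_{k,t}(\omega)=t^{-1}\int_0^t\E_\omega|U_sV\rangle\langle U_sV|\,\di s$, an operator on $\cu H_k$. Cut the time interval in \eqref{eq:mixing} into blocks of length $t$, and condition on the past in each block. By unitarity, the upper limit in \eqref{eq:mixing} is at most
\[
T\limsup_{k\to0}\max_\omega\norm{\Gamma_{k,t}(\omega)}_{HS}=T\max_\omega\norm{\Gamma_{0,t}(\omega)}_{HS}.
\]
The equality holds because the squared Hilbert--Schmidt norm is an average of $|\ip{U_sV,U'_{s'}V}_k|^2$, with $U'$ an independent copy of $U$, and so is continuous in $k$.

Now $\Gamma\mapsto\E_\omega U_s\Gamma(\omega(s))U_s^*$ is a contraction semigroup on the $L^2(\mu)$ functions with values in the Hilbert--Schmidt operators on $z_0^\perp$. By the mean ergodic theorem, $\Gamma_{0,t}$ converges to a fixed point $\Gamma$. By the analogue of \eqref{eq:gap}, $\Gamma$ does not depend on $\omega$, and it therefore commutes with all $\e^{tA_\omega}$. It is compact and self-adjoint, so its eigenspaces for non-zero eigenvalues are invariant and finite dimensional. Hence $\Gamma=0$.
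\end{proof}

\subsection{A Hardy inequality}
Put $s_0=3$ if $d=1$, and $s_0=2$ if $d\ge2$. For $R=1,2,4,\dots$ and a large fixed $C_2\ge3$, define
\[
|F|_R^2=\frac1R\,\cu E(F;r\1_{r\le C_2R})+\frac1{R^2}\norm{\1_{r\le3R}P_0^\perp F}^2+\frac1{R^2}\norm{\1_{r\le3R,\,|S|>s_0}F}^2 .
\]
This form involves only finitely many classes of strings.

\begin{lem}\label{lem:hardy}
Uniformly in $k$, $\sum_R|F|_R^2\le C\norm F_+^2$. For each $F\in\cu K_0$ and each $R$ there is a combination $\overline F$ of $Z_1,\dots,Z_{s_0}$, independent of $\omega$, such that
\begin{equation}\label{eq:P}
\norm{\1_{r\le3R}(F-\overline F)}\le CR\,|F|_R .
\end{equation}
\end{lem}

\begin{proof}
For $u\in\cu H_k$ let $u(S)$ be the norm of its component with support $S$. Let $S^b$ be the image of $S$ under the exchange of the sites of $b$. All sums below are taken modulo $N\Z^d$. By the triangle inequality,
\[
\cu D:=\sum_{S,b}\overline w_b(S)\,|u(S^b)-u(S)|^2\le C\,\cu E(u;1).
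\]
After summing geometric series in $R$, the first claim reduces to
\begin{equation}\label{eq:hardy}
\sum_{|S|>s_0}\frac{u(S)^2}{r(S)^2}\le C\,\cu D .
\end{equation}
We use the discrete Hardy inequality $\sum_y|\phi(y)|^2(1+|y|)^{-2}\le C\sum_y|\nabla\phi(y)|^2$ on $\ell^2(\Z^n)$, $n\ge3$ (see \cite{RS}).

If $d=1$, fix all sites of $S$ except the three rightmost. These three range over a copy of the cone $0\le y_1\le y_2\le y_3$, and their moves have weight at least $c$. Extend $u$ to $\Z^3$ by reflections. Since $|y|\le Cr$, we obtain \eqref{eq:hardy}.

If $d\ge2$, call $S$ \emph{good} if $S=S'\cup\{x^+,x^-\}$ with $S'\ne\emptyset$ and $\e^{\pm\beta x_1^\pm}>\sum_{y\in S'}\e^{\pm\beta y_1}$ for both signs. For fixed $S'$, the pair $(x^+,x^-)$ ranges over a product of two half-spaces, and its moves have weight at least $c$. Reflect to $\Z^{2d}$, with the origin at a corner whose transverse coordinates are those of a site of $S'$. This bounds the good part of the sum in \eqref{eq:hardy} by $C\cu D$.

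If $|S|\ge3$ and $S$ is not good, then for one of $e=\pm e_1$ all weights $w_x$, $x\in S$, are at most $\frac12$. Let $h(S)=\sum_{e=\pm e_1}\log\sum_{y\in S}\e^{\beta e\cdot y}$. We claim that, for $|S|\geq3$,
\begin{equation}\label{eq:drift}
\sum_b\big(h(S^b)-h(S)\big)\ge c\,\1_{S\text{ not good}} .
\end{equation}
For each sign of $e$, split $S$ into maximal runs of consecutive sites parallel to $e$. Let $w$ be the weight of the leading site of a run. The trailing site has weight at most $w$. So the moves of these two sites contribute at least
\[
\log\big[(1+w(\e^\beta-1))(1+w(\e^{-\beta}-1))\big]=\log\big[1+(\e^\beta+\e^{-\beta}-2)\,w(1-w)\big]\ge0 .
\]
Transverse moves do not change $h$, and the leading sites carry total weight at least $1-\e^{-\beta}$. This proves \eqref{eq:drift}.

Multiply \eqref{eq:drift} by $u(S)^2/r(S)^2$ and sum by parts. We have $|h(S^b)-h(S)|\le C\overline w_b$ and $|r(S^b)-r(S)|\le C$, and the weights of the bonds that meet $S$ have bounded sum. Adding the good sets, we find
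\[
\sum_{|S|\ge3}\frac{u(S)^2}{r(S)^2}\le C\cu D+C\sum_{|S|\ge3}\frac{u(S)^2}{r(S)^3}.
\]
The terms with large $r$ can be absorbed on the left. Each of the finitely many remaining classes is joined to a good set by finitely many moves, so it has $u(S)^2\le C\cu D$. This proves \eqref{eq:hardy}.

For \eqref{eq:P}, it suffices to treat the part of $u=P_0F$ with $|S|=n\le s_0$. Here every bond that meets $S$ has $\overline w_b\ge c$, so the off-diagonal strings are controlled directly by $O_x\le\nabla_b$. The coefficients of the other strings form a function on the translation classes of $n$-point sets, and $\cu E$ dominates its Dirichlet energy. For $n=1$ this graph is finite and connected. Otherwise it is, up to a finite fiber, a half-line, a quadrant, or $(\Z^d\setminus\{0\})/\pm1$ with $d\ge2$.

Let $\cu D_i$ be the energy in the $i$th dyadic annulus of this graph, enlarged to overlap its neighbors. Apply the Poincar\'e inequality on each annulus and telescope the means. With $\overline u$ the mean over the last annulus, the norm of $u-\overline uZ_n$ on $\{r\le3R\}$ is at most
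\[
C\sum_{2^i\le CR}2^i\cu D_i^{1/2}\le C\Big(R\sum_{2^i\le CR}2^i\cu D_i\Big)^{1/2}\le CR\,|F|_R ,
\]
provided $C_2$ is large enough.
\end{proof}

\subsection{A fluctuation--dissipation relation}
Fix $\bk\ne0$, on which constants may now depend. Let $f_\lambda=(\lambda+L)^{-1}J\in\cu K_0$. By \eqref{eq:resolvent},
\begin{equation}\label{eq:flambda}
\lambda\norm{f_\lambda}^2+\norm{f_\lambda}_+^2\le C,\qquad0<\lambda\le1 .
\end{equation}

\begin{lem}\label{lem:FD}
For every $\delta>0$ there are local $f$ and $\xi$, depending on $\omega$, such that
\begin{enumerate}
\item $J=Lf+\xi$ in $\cu K_0$;
\item $f(\omega)-f(\omega')$ is orthogonal to $z_0$ in $\cu H_0$ for all $\omega,\omega'$;
\item $|\ip{F,\xi}_k|\le\delta\norm F_+$ for all sufficiently small $k$ and all $F\in\cu K_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi$ be the function of $r$ that equals $1$ for $r\le R$, equals $0$ for $r\ge2R$, and is linear in between. Write $\cu E_R=\cu E(\,\cdot\,;\1_{R/2\le r\le3R})$. We claim that, for large $R$,
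\begin{equation}\label{eq:flux}
|\ip{u,[A,\chi]v}|\le\frac CR\Big(\cu E_R(u)^{1/2}\norm{\1_{r\le3R}v}+\norm{\1_{r\le3R}u}\,\cu E_R(v)^{1/2}\Big).
\end{equation}
It suffices to prove this in $\cu H$ for each $\omega$. Let $A_y$ be the term of $A_\omega$ that acts inside $Q=Q(y,N)$, and let $\chi_y=(\chi-\chi^Q)\1_{S\cap Q\ne\emptyset}$. Then
\[
\ip{u,[A_y,\chi]v}=-\ip{A_yu,\chi_yv}-\ip{\chi_yu,A_yv}.
\]
By \eqref{eq:r}, $|\chi_y|\le Ch_y/R$, where $h_y$ is $\overline w_y^Q$ restricted to the strings that meet $Q$ and have $R-C\le r^Q\le2R+C$. Now $\sum_yh_y\le C\1_{r\le3R}$. Also $h_y$ commutes with $A_y$ and with $\nabla_b$ for $b\subset Q$, so $\sum_y\norm{h_y^{1/2}A_yu}^2\le C\cu E_R(u)$ by \eqref{eq:poinc}. The Cauchy--Schwarz inequality gives \eqref{eq:flux}. In $\cu K_0$ it involves finitely many coefficients, so it also holds for formal series.

Put $v=f_\lambda-\overline{f_\lambda}$, with $\overline{f_\lambda}$ from Lemma \ref{lem:hardy}, and let $f=\chi v$. This element is local. The function $\omega\mapsto\ip{z_0,f_\lambda(\omega)}$ is annihilated by $\lambda+B$, so it vanishes; this gives (2). Since $LZ_n=0$ as a formal series, and $\chi J=J$,
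\[
J-Lf=\lambda\chi f_\lambda+[A,\chi]v .
\]
The left hand side is orthogonal to each $Z_n$. So in pairing it with $F\in\cu K_0$ we may replace $F$ by $F-\overline F$, which does not change $\cu E_R(F)\le C|F|_R^2$. By \eqref{eq:P}, \eqref{eq:flambda} and \eqref{eq:flux},
\[
|\ip{F,J-Lf}|\le C\big(R\sqrt\lambda+|f_\lambda|_R\big)\,|F|_R .
\]
Fix $j$ large dyadic values of $R$, and then $\lambda$ so small that $R^2\lambda\le1/j$ for all of them. By Lemma \ref{lem:hardy} and \eqref{eq:flambda}, one of them has $|f_\lambda|_R^2\le C/j$. For this $R$,
\[
|\ip{F,J-Lf}|\le Cj^{-1/2}|F|_R,\qquad F\in\cu K_0 .
\]

It remains to pass to $k\ne0$. Write $|F|_R^2=\ip{F,M_RF}$. The operator $M_R$ is periodic, preserves local elements, and has finite rank on $\cu K_0$. By the last inequality there is a local $g$ with $J-Lf=M_Rg$ and $|g|_R\le Cj^{-1/2}$ in $\cu K_0$. Let $\xi=M_Rg$, as a local element. In $\cu K_k$ we have $|\ip{F,\xi}_k|\le|F|_R|g|_R\le C\norm F_+|g|_R$, and $|g|_R$ is continuous in $k$. Taking $j$ large proves (3).
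\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $0<\delta<1$, and take $f,\xi$ from Lemma \ref{lem:FD}. Below, the constants $C,c$ do not depend on $\delta$, but the terms $O(\cdot)$ may.

\emph{Existence of $D$.} In $\cu K_0$ we have $f_\lambda-f=(\lambda+L)^{-1}\xi-u$, where $u=\lambda(\lambda+L)^{-1}f$. Here $\norm{Lu}\le2\lambda\norm f$ and $\norm{P_0^\perp u}^2\le C\lambda\norm f^2$. So Lemma \ref{lem:coercive} gives
\begin{equation}\label{eq:cauchy}
\limsup_{\lambda\downarrow0}\norm{f_\lambda-f}_+\le C\delta .
\end{equation}
As $\delta$ is arbitrary, $\ip{J,f_\lambda}$ converges. It is real, since $J$ and $f_\lambda$ are self-adjoint and $\nu$ is a trace. By Pillet's formula it is the integral in \eqref{eq:GK}. Write $\sigma=\bk\cdot D\bk$. Since $\norm{z_0}^2=N^d\rho(1-\rho)$,
\begin{equation}\label{eq:Jf}
\big|\ip{J,f}-\sigma\norm{z_0}^2\big|\le C\delta .
\end{equation}

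\emph{An approximate eigenvector.} Let $\epsilon=\tau^{-1/2}$ and $k=\epsilon\bk$. A direct computation gives $Az_k=\im\epsilon J+\epsilon^2G_0+O(\epsilon^3)$ in $\cu K_k$, with $G_0$ local. Two local elements that agree in $\cu K_0$ differ by a finite sum of terms $(\tau_y-1)g$, and $\tau_y$ acts on $\cu K_k$ as $\e^{-\im k\cdot y}$. Therefore
\[
L(z_k+\im\epsilon f)=-\im\epsilon\xi+\epsilon^2G+O(\epsilon^3)
\]
for some local $G$. By Lemma \ref{lem:ergodic} there are $\gamma\in\C$ and a local $h$ with $\norm{G-\gamma z_0+Lh}<\delta$ in $\cu K_0$. For small $\epsilon$, the vector $F=z_k+\im\epsilon f+\epsilon^2h$ then satisfies
\begin{equation}\label{eq:eigen}
LF=\epsilon^2\gamma z_k-\im\epsilon\xi+\epsilon^2\xi',\qquad\norm{\xi'}\le\delta .
\end{equation}
Pair this with $z_k$. Since $Az_k$ is off-diagonal, the left hand side gives $\ip{Az_k,F}=\epsilon^2\ip{J,f}_0+O(\epsilon^3)$. On the right, $|\ip{z_k,\xi}|\le\delta\norm{z_k}_+\le C\delta\epsilon$. With \eqref{eq:Jf} we obtain $|\gamma-\sigma|\le C\delta$.

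\emph{Positivity.} In the formal sum represented by $F$, the coefficient of $n_0-\rho$ is $1+O(\epsilon)$. The coefficient of $n_{Ne_l}-\rho$ is $\e^{\im\epsilon N\bk_l}$ times it. Hence $\norm F_+\ge c\epsilon$ for small $\epsilon$. On the other hand, \eqref{eq:coercive} and \eqref{eq:eigen} give
\[
\norm F_+\le C\epsilon\big(\norm{P_0^\perp f}+\delta\big)+O(\epsilon^2).
\]
Taking $\delta$ small and using \eqref{eq:cauchy}, we find $\liminf_{\lambda\downarrow0}\norm{P_0^\perp f_\lambda}>0$. By \eqref{eq:gap}, $\ip{J,f_\lambda}\ge c\norm{P_0^\perp f_\lambda}^2$, so $\sigma>0$.

\emph{The heat equation.} Let $Y_\epsilon(t)=\ip{f_0-1,U_{t/\epsilon^2}z_k}_k$. By \eqref{eq:FT} this is the sum in \eqref{eq:main}. It is uniformly bounded, and $Y_\epsilon(0)\to\overline m$. Apply \eqref{eq:dynkin} to $F$ at time $t/\epsilon^2$, insert \eqref{eq:eigen}, and pair with $f_0-1$. The result is
\begin{equation}\label{eq:ODE}
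Y_\epsilon(t)=Y_\epsilon(0)-\sigma\int_0^tY_\epsilon(s)\,\di s+\cu R_\epsilon(t).
\end{equation}
We estimate the remainder in root mean square, uniformly for $t\le T$. Replacing $F$ by $z_k$ at the endpoints costs $O(\epsilon)$. The terms with $\gamma-\sigma$ and $\xi'$ contribute at most $CT\delta$. By \eqref{eq:KV}, the term with $\xi$ contributes at most $C\delta(T+\epsilon^2)^{1/2}$. The martingale has variance at most
\[
C\epsilon^2\sum_{\omega,\omega'}\int_0^{T/\epsilon^2}\E\,\big|\ip{f_0-1,U_s(f(\omega)-f(\omega'))}_k\big|^2\,\di s+O(\epsilon^2),
\]
which tends to zero by Lemma \ref{lem:FD}(2) and \eqref{eq:mixing}. The remainder is defined by \eqref{eq:ODE} and does not depend on $\delta$. Hence $\sup_{t\le T}\E|\cu R_\epsilon(t)|^2\to0$, and Gronwall's inequality gives \eqref{eq:main}.

\emph{The second moment.} For fixed $t$, expand the identity
\[
2\norm{z_k}^2-2\Re\ip{z_k,U_tz_k}_k=\Big\Vert\int_0^tU_sA_{\omega(s)}z_k\,\di s\Big\Vert^2
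\]
to second order in $\epsilon$. Since $\sum_y\cu S_t(x,y)=\rho(1-\rho)$, this gives
\[
\sum_{x\in\Lambda}\sum_y\big(\bk\cdot(y-x)\big)^2\cu S_t(x,y)=\Big\Vert\int_0^tU_sJ\,\di s\Big\Vert^2_{\cu H_0}.
\]
Write $J=Lf+\xi$. By \eqref{eq:dynkin} and \eqref{eq:KV}, the integral equals the martingale of $f$, up to a bounded term and a term of root mean square at most $C\delta\sqrt{1+t}$. The martingale has mean square $2t\Re\ip{f,J-\xi}$. By \eqref{eq:flambda}, \eqref{eq:cauchy} and \eqref{eq:Jf}, this differs from $2t\sigma\norm{z_0}^2$ by at most $C\delta t$. Letting $t\to\infty$ and then $\delta\to0$ proves \eqref{eq:msd}. \qed

\end{document}
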